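\documentclass[12pt]{article}
\usepackage[a4paper,margin=0.98in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\eps{{\varepsilon}}
\def\1{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:all}}
\newtheorem*{thmC}{Theorem \ref{thm:upper}}

\begin{document}
\title{A near-quadratic bound for distances between\\ points and their spanned lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-25pt}
\begin{abstract}
We show that $m$ points in $\R^2$ determine $\Omega(m^{2-\eps})$ distinct distances to the lines that they span, unless most of them lie on an algebraic curve whose degree is bounded in terms of $\eps$. The exponent $2$ is best possible, and the previous bound was $\Omega(m^{7/5})$. We deduce that any $m$ non-collinear points determine $\Omega(m^{3/2})$ such distances, improving the bound $\Omega(m^{4/3})$ of Sharir, Smorodinsky, Valculescu, and de Zeeuw. Finally, we construct $n$ points and $n$ lines with only $O(n^{1-c})$ distinct point-line distances, for a constant $c>0$. Thus the Guth--Katz theorem has no analogue for arbitrary sets of points and lines.
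\end{abstract}

\section{Introduction}

The distinct distances problem of Erd\H os \cite{Er46} asks how few distances $n$ points in the plane can determine. The grid gives $O(n/\sqrt{\log n})$, and Guth and Katz \cite{GK} proved the lower bound $\Omega(n/\log n)$. Number theory has recently changed the picture for two related questions. Towers of number fields yield sets with $n^{1+c}$ unit distances (a construction of OpenAI; see Alon et al.\ \cite{Remarks}). In the other direction, a preprint of OpenAI \cite{Pinned} uses the product formula to show that almost every point of a planar set determines $n^{1-\eps}$ distances.

Sharir, Smorodinsky, Valculescu, and de Zeeuw \cite{SSVZ} began the study of distinct distances \emph{between points and lines}. They posed two main problems, one for the lines spanned by the points and one for arbitrary lines. This paper concerns both.

\paragraph{Distances between points and their spanned lines.}
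For a finite set $P\subset\R^2$, let $\ell_{bc}$ be the line through distinct $b,c\in P$. Let $H(P)$ be the number of distinct distances $d(a,\ell_{bc})$ with $a,b,c\in P$. Apart from zero, these are the altitudes of the triangles spanned by $P$. Let $H_b(P)$ be the number obtained when $b$ is fixed.

It is shown in \cite{SSVZ} that $m$ points spanning $\Omega(m^2)$ lines have $H(P)=\Omega(m^{7/5})$, while the grid has $H(P)=O(m^2)$. Our main result determines the exponent for all sets that are not concentrated on a curve of low degree.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there are $d$ and $c_\eps>0$ with the following property. If every algebraic curve of degree at most $d$ misses at least $r\ge1$ points of a finite set $P\subset\R^2$, then some $b\in P$ satisfies
\[H(P)\ge H_b(P)\ge c_\eps\, r^{2-\eps}.\]
\end{theorem}

A curve of degree $d$ contains $O(d\sqrt m)$ points of the $\sqrt m\times\sqrt m$ grid, so the exponent $2$ cannot be improved. The proof uses compactness and gives no explicit values for $d$ or $c_\eps$.

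Let $H(m)$ be the minimum of $H(P)$ over all non-collinear sets of $m$ points. The bound in \cite{SSVZ} is $H(m)=\Omega(m^{4/3})$. Theorem \ref{thm:main} reduces this problem to points on a curve, where the proximity technique of Solymosi and Zahl \cite{SZ} applies.

\begin{theorem}\label{thm:all}
We have $H(m)=\Omega(m^{3/2})$.
\end{theorem}

We do not determine the exponent of $H(m)$ itself. By Theorem \ref{thm:main}, a set with at most $m^{2-\eps}$ distances would have all but $o(m)$ of its points on a curve of bounded degree. That case remains open, even when all points but one are collinear.

\paragraph{Distances between points and arbitrary lines.}
Let $D(m,n)$ be the minimum number of distinct distances between $m$ points and $n$ lines in $\R^2$. For $m^{1/2}\le n\le m^2$, the bounds in \cite{SSVZ} are $D(m,n)=\Omega(m^{1/5}n^{3/5})$ and $D(m,n)\le\lceil n/2\rceil$. Its authors observed that the proof of Guth and Katz breaks down for this problem. We show that the corresponding statement is false.

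\begin{theorem}\label{thm:upper}
For every $\eps>0$ there is $c>0$ such that $D(m,n)=O(n^{1-c})$ whenever $m\le n^{2-\eps}$.
\end{theorem}

The exponent $2$ in this range is sharp, because the lower bound of \cite{SSVZ} gives $D(n^2,n)=\Omega(n)$. The arithmetic input is taken from the unit distance construction \cite{Remarks}.

\paragraph{The method.}
The proof of Theorem \ref{thm:main} takes its starting point from \cite{Pinned}. We move the points into a number field and use the coordinates $z=x+iy$ and $w=x-iy$. We read the product formula as an identity for the overlaps of pairs of points, and derive a variance estimate from it. Identity \eqref{eq:design} and Lemma \ref{lem:equi} are our versions of these steps, and we prove them in full.

The argument in \cite{Pinned} then uses the fact that $w$ is a M\"obius function of $z$ on a circle. No such relation is available here, since $d(a,\ell_{bc})$ involves a third point. We use instead the poles of $d(a,\ell_{bc})^2$, which occur when $b$ and $c$ are close in exactly one of the two coordinates. A determinant estimate in the spirit of Bombieri and Pila \cite{BP} shows that they are rarely very close in both. This lets us pass to smaller and smaller subsets on which the level sets of the distance stay large, until the level sets become equidistributed. A second determinant then shows that $z$ and $w$ are independent at a typical place, in analogy with Yuan's equidistribution theorem \cite{Yuan}. Convexity forces the triangles in our subsets to have shapes of small arithmetic height, and this contradicts the Szemer\'edi--Trotter theorem.

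\paragraph{Outline.}
Section \ref{sec:prelim} collects the incidence bounds and arithmetic facts that we use. Theorems \ref{thm:main}, \ref{thm:all}, and \ref{thm:upper} are proved in Sections \ref{sec:main}, \ref{sec:all}, and \ref{sec:upper}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Incidence bounds}

The first bound follows from the complex Szemer\'edi--Trotter theorem \cite{Toth,Zahl} by generic projection and dyadic summation.

\begin{theorem}\label{thm:ST}
Given $m$ points in $\C^d$ with at most $s$ on a line, $O(m^2/k+ms)$ pairs of them lie on lines that contain at least $k\ge2$ of the points.
\end{theorem}

The second is polynomial partitioning \cite{GK}, together with the standard bound for the number of parts met by a curve (see \cite{SoTa}).

\begin{theorem}\label{thm:part}
Given $m$ points in $\R^2$ and $R\ge1$, there is a curve $Z$ of degree $O(R)$ such that each component of $\R^2\setminus Z$ contains at most $m/R^2$ of the points. Any curve of degree $d$ meets $O_d(R)$ of these components.
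\end{theorem}

\begin{theorem}[Fox et al.\ \cite{FPSSZ}]\label{thm:fox}
A bipartite graph between two sets of at most $N$ points in $\R^2$, which is defined by a semi-algebraic relation of bounded complexity and contains no $K_{5,5}$, has $O(N^{4/3})$ edges.
\end{theorem}

\subsection{Arithmetic facts}

See \cite{BG} for the basic properties of heights. Let $K\subset\C$ be a number field containing $i$. For each place $v$ of $K$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\Q$. We write
\[\int f_v\,dv=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}f_v .\]
Put $e_v=1$ if $v$ is archimedean and $e_v=0$ otherwise. Then $\int e_v\,dv=1$, and the product formula says that $\int\log|x|_v\,dv=0$ for $x\ne0$.

Let $\|x\|_v$ be $(1+|x|_v^2)^{1/2}$ at archimedean places and $\max(1,|x|_v)$ elsewhere. The \emph{height} of $x$ is $h(x)=\int\log\|x\|_v\,dv$. The word height always has this meaning below. The height does not depend on $K$ and is invariant under conjugation. A sum, product, or quotient of $x$ and $y$ has height at most $h(x)+h(y)+O(1)$. If a nonzero polynomial of bounded degree has coefficients of height at most $T$, its roots have height $O(T+1)$.

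For distinct $x,y\in K$ put
\[g_v(x,y)=\log\frac{\|x\|_v\|y\|_v}{|x-y|_v}\ge0,\qquad g_v(x,\infty)=\log\|x\|_v .\]
Then $e^{-g_v}$ is the chordal metric on $K\cup\{\infty\}$, and $\int g_v(x,y)\,dv=h(x)+h(y)$. The next lemma expresses $g_v$ as the measure of a family of sets.

\begin{lemma}\label{lem:cells}
For each place $v$ there is an indexed family of subsets $C$ of $K\cup\{\infty\}$, called \emph{cells}, with \emph{depths} $r(C)>0$, and a measure $\omega_v$ on this family, such that for $x\ne y$ and $0\le R\le R'$:
\begin{itemize}
\item[$(a)$] $\omega_v\{C\ni x,y\}=g_v(x,y)$, and every $C\ni x,y$ has $r(C)\le g_v(x,y)+e_v$;
\item[$(b)$] $\omega_v\{C\ni x: r(C)\le R\}\le 2R$;
\item[$(c)$] $\omega_v\{C\ni x,y: R<r(C)\le R'\}=\min(R',g_v(x,y))-\min(R,g_v(x,y))+O(e_v)$.
\end{itemize}
\end{lemma}
\begin{proof}
At a non-archimedean place, the cells of depth $r$ are the closed chordal balls of radius $e^{-r}$. They form a partition, and we take $dr$ times counting measure.

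At an archimedean place, view the Riemann sphere as the boundary of hyperbolic space with center $o$. The cells are the caps that bound half-spaces not containing $o$, and the depth is the distance from $o$ to the half-space. Use the invariant measure $4\cosh^2r\,dr\,dn$ on planes, where $dn$ is the uniform probability measure on directions. By Crofton's formula (see \cite{Rob}), the planes separating two points $p,q$ have measure $\operatorname{dist}(p,q)$. So those separating both from $o$ have measure $\frac12(\operatorname{dist}(o,p)+\operatorname{dist}(o,q)-\operatorname{dist}(p,q))$. This tends to $g_v(x,y)$ as $p\to x$ and $q\to y$ along rays from $o$.

A cap of depth $r$ has angular radius $\arccos(\tanh r)$, so its chordal diameter is $1/\cosh r$. This completes $(a)$. It also shows that the depths of the caps containing $x$ have density $2\cosh^2r\,(1-\tanh r)=1+e^{-2r}$. That gives $(b)$, and together with $(a)$ it gives $(c)$.
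\end{proof}

The following fact is used only in Section \ref{sec:upper}. It comes from Lemma 2.2 and the proof of Theorem 1.1 in \cite{Remarks}, with the parameter $k$ there taken large enough. The tower in that proof is an infinite pro-$2$ extension, so it has subfields of every degree $2^j$.

\begin{theorem}\label{thm:tower}
There are positive integers $q$ and $\Delta_0$ such that, for every power of two $f\ge2$, there is a totally real field $L$ of degree $f$ and discriminant at most $\Delta_0^f$ for which $q^{-1}\mathcal O_{L(i)}$ has at least $2\cdot4^f$ elements of modulus $1$ in every complex embedding.
\end{theorem}

\section{Distances between points and spanned lines}\label{sec:main}

This section is devoted to the main theorem.

\begin{thmA}
For every $\eps>0$ there are $d$ and $c_\eps>0$ such that, if every curve of degree at most $d$ misses at least $r\ge1$ points of $P$, then $H_b(P)\ge c_\eps r^{2-\eps}$ for some $b\in P$.
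\end{thmA}

\subsection{Setup}\label{subsec:setup}

Suppose that the theorem fails for some $\eps\in(0,1)$. Then for every $n$ there are $r\ge n^5$ and a set $P$ with $H_b(P)\le r^{2-\eps}$ for all $b$, such that every curve of degree at most $n^2$ misses at least $r$ points of $P$.

Call an irreducible curve of degree at most $n$ heavy if it contains at least $r/n$ of the points. If there are fewer than $n$ heavy curves, delete the points on them. Otherwise, keep only $\lceil r/n\rceil$ points from each of $n$ heavy curves. By B\'ezout's theorem, in both cases $\Omega(r)$ points remain, and each irreducible curve of degree at most $n$ contains a fraction $O(1/n)$ of them. We thus have a sequence of sets $P$, of sizes $m\to\infty$, such that
\begin{itemize}
\item[(A)] for each fixed $d$, the maximum number of points of $P$ on a curve of degree at most $d$ is $o(m)$;
\item[(B)] $H_b(P)=O(m^{2-\eps})$ for all $b\in P$.
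\end{itemize}
The coincidences among the distances, and the list of subsets lying on a curve of each degree up to $n$, are first-order conditions on the coordinates. By Tarski's transfer principle, we may assume that each $P$ has its coordinates in a number field $K\ni i$. No estimate below depends on $K$.

We suppress the index $n$ and take all limits along a fixed nonprincipal ultrafilter. Thus a nonnegative quantity is either $o(1)$ or $\Omega(1)$. An event holds \emph{with high probability} (w.h.p.) if its probability is $1-o(1)$.

For $p=(x,y)$ put $z_p=x+iy$ and $w_p=x-iy$, and write $z_{pq}=z_p-z_q$ and $w_{pq}=w_p-w_q$. Both coordinates are injective on $P$. Taking real or imaginary parts shows that (A) also holds for complex curves in these coordinates. For $b\ne c$ define
\[\Delta(a,b,c)=z_{ab}w_{bc}-w_{ab}z_{bc}=z_{ac}w_{bc}-w_{ac}z_{bc},\qquad \lambda_{bc}=\frac{z_{bc}}{w_{bc}},\]
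\begin{equation}\label{eq:F}
F(a,b,c)=\frac{\Delta(a,b,c)^2}{z_{bc}w_{bc}}=\frac{(z_{ab}-\lambda_{bc}w_{ab})^2}{\lambda_{bc}}=-4\,d(a,\ell_{bc})^2 .
\end{equation}
The function $F$ is symmetric in $b$ and $c$, and in $z$ and $w$. For fixed $b$, we call the level sets of $(a,c)\mapsto F(a,b,c)$ \emph{fibers}. A pair $(a,c)$ is \emph{light} if at most $\log^2m$ points $a'\in P$ have $F(a',b,c)=F(a,b,c)$.

\begin{lemma}\label{lem:fibers}
Let $P_1\subset P$ have size $\Omega(m)$. For uniformly random $b\in P$ and $a,c\in P_1$, w.h.p.\ the pair $(a,c)$ is light and its fiber contains at least $m^{\eps/2}$ light pairs from $P_1^2$.
\end{lemma}
\begin{proof}
By (A) and Theorem \ref{thm:ST}, w.h.p.\ $\ell_{bc}$ contains at most $\log m$ points. Fix $b$ and consider only such $c$. For $a\ne a'$, the line $\ell_{aa'}$ is parallel to $\ell_{bc}$ for at most $\log m$ of them. Hence there are $O(m^2\log m)$ triples $(a,a',c)$ in which $a$ and $a'$ have the same signed distance to $\ell_{bc}$. Ignoring signs at most doubles this count. By Markov's inequality, $(a,c)$ is light w.h.p. By (B), only $O(m^{2-\eps/2})$ light pairs of $P_1^2$ lie in fibers with fewer than $m^{\eps/2}$ such pairs.
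\end{proof}

A \emph{frame} is a change of coordinates $z\mapsto(z-z_p)/z_{qp}$ with distinct $p,q\in P$. It is a similarity, so it preserves (A) and (B). For a point $p$ put $h(p)=h(z_p)+h(w_p)=2h(z_p)$.

\begin{lemma}\label{lem:frame}
If in some frame $\Omega(m)$ points have height at most $T_1$, where $T_1\ge1$, then in that frame all but $o(m)$ points have height $O(T_1)$.
\end{lemma}
\begin{proof}
Let $P_1$ be the given set of points. By Lemma \ref{lem:fibers}, for all but $o(m)$ points $b$, at least half of the pairs in $P_1^2$ lie in fibers that, within $P_1^2$, involve three or more points $c$. Fix such a $b$. Any two pairs $(a,c),(a',c')\in P_1^2$ in a common fiber give a polynomial
\[Q(x)=\Delta(a,x,c)^2z_{xc'}w_{xc'}-\Delta(a',x,c')^2z_{xc}w_{xc}\]
in $x=(z_x,w_x)\in\C^2$. It has degree at most four, has coefficients of height $O(T_1)$, and vanishes at $b$.

Suppose that all these polynomials vanish on an irreducible curve $\gamma$ of degree at most four, on which $z$, say, is not constant. By (A), for all but $o(m)$ points $c$ there is $x\in\gamma$ with $z_x=z_c$ and $w_x\ne w_c$. Choose such a $c$, and $a\ne c$, so that the fiber of $(a,c)$ in $P_1^2$ involves three points $c'$. Since $\Delta(a,x,c)=z_{ac}w_{xc}\ne0$, each of them satisfies $z_{c'}=z_x$ or $w_{c'}=w_x$. At most two points do so, a contradiction.

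Hence one of the polynomials is nonzero, and it is coprime to a combination of at most four others with bounded integer coefficients. Taking resultants gives $h(b)=O(T_1)$.
\end{proof}

Let $T$ be the least number $T\ge1$ such that, in some frame, at least half of the points have height at most $T$. Fix this frame. After deleting $o(m)$ points, every point has height $O(T)$, and the average of $1+h(p)$ is $\Theta(T)$. We will show that $T\to\infty$, and that in another frame $\Omega(m)$ points have height $o(T)$. By Lemma \ref{lem:frame}, this contradicts the choice of $T$.

\subsection{Blocks and poles}

Take two copies of the cells at every place, called $z$-cells and $w$-cells. A point lies in a cell if its corresponding coordinate does. Let $\omega=\int\omega_v\,dv$ be the resulting measure on all cells. For distinct $p,q\in P$,
\begin{equation}\label{eq:design}
\omega\{C\ni p,q\}=h(p)+h(q)=O(T).
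\end{equation}
Write $g^z_v(p,q)=g_v(z_p,z_q)$ and $g^w_v(p,q)=g_v(w_p,w_q)$, and set both to $0$ if $p=q$. Put
\[h_v(p)=\log\|z_p\|_v+\log\|w_p\|_v,\qquad s_v=\min(g_v^z,g_v^w),\]
\[G_v(p,q)=g_v^z(p,q)+g_v^w(p,q)+h_v(p)+h_v(q).\]
For $p\ne q$, both $\log|z_{pq}|_v$ and $\log|w_{pq}|_v$ have absolute value at most $G_v(p,q)$. Also $\int G_v(p,q)\,dv=O(T)$.

A \emph{random block} $X$ is a random member of a finite indexed family of subsets of $P$, each of size at least two. Conditioning on $X$ means conditioning on its index. Given $X$, let $(b,c)$ be a uniformly random pair of distinct points of $X$, and let $a$ be an independent uniformly random point \emph{of the whole set $P$}. We call $X$ \emph{spread} if $(b,c)$ takes each value with probability $O(m^{-2})$.

Let $\nu$ be the uniform measure on $X$. Put $F=F(a,b,c)$ and $Y=(X,b,F)$, and let $\nu_Y$ be the conditional law of $c$ given $Y$. We use two local scales,
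\[\theta_v=e_v+\frac1{m^2}\sum_{p,q\in P}G_v(p,q),\qquad \sigma_v=\theta_v+\E\big[G_v(a,b)+G_v(b,c)\mid X\big].\]
Both have integral $\Theta(T)$.

Some estimates below have the form $o(T)$ for every sequence $L\to\infty$. By diagonalization, such an estimate also holds for fixed $L$, with a bound $\delta(L)T$ such that $\delta(L)\to0$ as $L\to\infty$.

\begin{lemma}\label{lem:both}
If $X$ is spread and $L\to\infty$, then
$\E\int s_v(b,c)\,\1[s_v(b,c)>L\theta_v]\,dv=o(T)$.
\end{lemma}
\begin{proof}
It suffices to treat independent uniform $b,c\in P$. Fix an even $k$, put $N=k^2$, and choose $x_1,\dots,x_N\in P$ uniformly and independently. Let $V$ be the determinant whose $l$th row is $(z_{x_l}^iw_{x_l}^j)_{0\le i,j<k}$. Choosing the rows one at a time and using (A), we see that $V\ne0$ w.h.p.

At a place $v$, rescale each row so that its entries are monomials in the coordinates of two unit vectors, which represent $z_{x_l}$ and $w_{x_l}$ on the projective line. Row $l$ then differs from a multiple of row $j$ by at most $(4k)^{e_v}e^{-s_v(x_l,x_j)}$ in each entry. Subtract from each row the best such multiple of an earlier row. This gives
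\[\log|V|_v\le k\sum_lh_v(x_l)+e_vN\log(4kN)-\sum_{l\ge2}\max_{j<l}s_v(x_l,x_j).\]
Apply the product formula and keep the terms with $l>N/2$. The event $V=0$ contributes $o(T)$, so
\[\E\int\max_{j\le N/2}s_v(x_N,x_j)\,dv=O(kT).\]
Fix $v$, $b$, and $t>L\theta_v/2$, and let $p$ be the fraction of points $c$ with $s_v(b,c)\ge t$. Any two of these points have $g_v^z\ge t-e_v$. The definition of $\theta_v$ therefore gives $p=o(1)$, uniformly. So one of $N/2$ random points is among them with probability at least $Np/4$. Integrating over $t$, we get
\[\E\int\big(s_v(b,c)-L\theta_v/2\big)^+dv=O(T/k).\]
Since $k$ is arbitrary, the lemma follows.
\end{proof}

Let $\mathcal C(Y)$ be the family of cells that contain $b$ or $\infty$ and have depth at most $2\log\|F\|_v$, where $v$ is the place of the cell. Since $h(F)=O(T)$, Lemma \ref{lem:cells}$(b)$ gives $\omega(\mathcal C(Y))=O(T)$. This family depends on $c$ only through $F$. The next lemma says that it still captures the small cells shared by $b$ and $c$.

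\begin{lemma}\label{lem:poles}
If $X$ is spread and $0<\eta=o(1)$, then
\[\E\,\omega\{C\ni b,c:\ \nu(C)\le\eta,\ C\notin\mathcal C(Y)\}=o(T).\]
\end{lemma}
\begin{proof}
Put $L=\eta^{-1/2}$, and consider only cells with $\nu(C)\le\eta$. The cells containing $b$ of depth at most $100(G_v(a,b)+L\theta_v)$ have measure $O(LT)$. Given $X,a,b$, each of them contains $c$ with probability at most $\eta$, so they contribute $O(\eta LT)=o(T)$. The same argument, with $b$ and $c$ exchanged, disposes of the cells of depth at most $100h_v(c)$. Lemma \ref{lem:both} disposes of the remaining cells of depth at most $100s_v(b,c)$. The event $a=b$ contributes $O(T/m)$.

Let $C\ni b,c$ be any other cell, say a $z$-cell of depth $r$. Then $G_v(a,b)$, $h_v(c)$, $s_v(b,c)$, and $e_v$ are all less than $r/100$. We have $g_v^z(b,c)\ge0.99r$, and hence $g_v^w(b,c)<r/100$. It follows that $|\lambda_{bc}|_v\le e^{-0.96r}$, while $|z_{ab}|_v\ge e^{-r/100}$ and $|w_{ab}|_v\le e^{r/100}$. By \eqref{eq:F}, $|F|_v\ge e^{r/2}$, so $C\in\mathcal C(Y)$.
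\end{proof}

Put $\kappa=\eps/3$ and $\tau=m^{-\kappa/2}$. A cell is \emph{small} if $\nu(C)\le\tau$, and \emph{large} otherwise.

\begin{lemma}\label{lem:block}
There is a spread random block $X$, always of size at least $m^\kappa$, such that $\nu_Y(\{c\})\le m^{-\kappa}$ w.h.p.\ and
\begin{equation}\label{eq:stable}
\E\,\omega\{C\ni b,c:\ C\text{ small}\}=o(T).
\end{equation}
\end{lemma}
\begin{proof}
Call a random block rich if $\nu_Y(\{c\})\le m^{-\eps/2}(\log m)^{O(1)}$ w.h.p. A rich block has $|X|\ge m^\kappa$ w.h.p. By Lemma \ref{lem:fibers}, the block $X=P$ is spread and rich.

Suppose that $X$ is spread and rich, but the left side of \eqref{eq:stable} is $\Omega(T)$. Take the product of the law of $(X,a,b,c)$ with $\omega$, restrict it to small cells $C\ni b,c$, and normalize. Put $X'=X\cap C$, indexed by the pair $(X,X\cap C)$. Given $X'$, the pair $(b,c)$ is uniform in $X'$, and $a$ is independent and uniform in $P$. By \eqref{eq:design}, the new law of $(X,a,b,c)$ is at most a constant times the old one. So $X'$ is spread, and events of high probability keep this property.

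By Lemma \ref{lem:poles}, $C\in\mathcal C(Y)$ w.h.p.\ under the new law. Under the old law, conditioning on $Y$ gives
\[\E\,\omega\{C\in\mathcal C(Y):\ c\in C,\ \nu_Y(C)\le1/\log m\}=O(T/\log m).\]
Hence $\nu_Y(C)>1/\log m$ w.h.p.\ under the new law. The law of $c$ given $(X',b,F)$ is $\nu_Y$ conditioned on $C$. Therefore $X'$ is rich.

Since $|X'|\le\tau|X|$, this step can be performed at most $2/\kappa$ times. So we reach a spread rich block that satisfies \eqref{eq:stable}. Finally, we condition on $|X|\ge m^\kappa$.
\end{proof}

From now on $X$ is the block of Lemma \ref{lem:block}. It inherits property (A).

\begin{lemma}\label{lem:generic}
For fixed $d$ and $\beta>0$, w.h.p.\ no curve of degree at most $d$ contains $\beta|X|$ points of $X$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:part} to $P$ with a fixed $R$. By (A) and spreadness, w.h.p.\ $Z$ contains at most $\beta|X|/2$ points of $X$. If in addition a curve of degree at most $d$ contains $\beta|X|$ points of $X$, then $O_d(R)$ components together contain $\beta|X|/2$ points of $X$. Given such an $X$, the points $b,c$ lie in the same component with probability $\Omega_d(\beta^2/R)$. By spreadness, they do so with overall probability $O(1/R^2)$. Thus such blocks have probability $O_d(1/(\beta^2R))$, and $R$ is arbitrary.
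\end{proof}

\subsection{Equidistribution of the fibers}

\begin{lemma}\label{lem:equi}
If $\mathcal A(Y)$ is a family of cells determined by $Y$, of measure $O(T)$, then
\[\E\int_{\mathcal A(Y)}|\nu_Y(C)-\nu(C)|\,d\omega=o(T).\]
\end{lemma}
\begin{proof}
Let $\nu'$ be the restriction of $\nu_Y$ to its atoms of mass at most $m^{-\kappa}$. The expected mass removed is $o(1)$, so it suffices to prove the estimate for $\nu'$. Put $\pi(C)=\sum\nu'(\{p\})\nu'(\{q\})$, where the sum is over ordered pairs of distinct $p,q\in C$. Then $\nu'(C)^2\le\pi(C)+m^{-\kappa}\nu'(C)$.

Let $I=\E\int_{\rm large}\nu(C)^2d\omega$. By \eqref{eq:design} and \eqref{eq:stable},
\[\E\int\pi(C)\,d\omega\le2\,\E\,h(c)=\E\,\omega\{C\ni b,c\}\le I+o(T).\]
A large cell has at least two points of $X$. So for each $p\in X$, \eqref{eq:design} shows that the integral of $\nu(C)$ over the large cells containing $p$ is $O(T)$. Since $c$ is uniform on $X$, it follows that
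\[\E\int_{\rm large}\nu'(C)\nu(C)\,d\omega=I-o(T),\qquad \int_{\rm large}\nu'(C)\,d\omega=O(T/\tau).\]
Expanding the square and using $m^{-\kappa}/\tau=o(1)$, we obtain
\[\E\int_{\rm large}(\nu'(C)-\nu(C))^2d\omega+\E\int_{\rm small}\pi(C)\,d\omega=o(T).\]
For a small cell, $(\nu'(C)-\nu(C))^2\le\pi(C)+m^{-\kappa}+\tau^2$. The Cauchy--Schwarz inequality on $\mathcal A(Y)$ completes the proof.
\end{proof}

In particular, for $\eta=o(1)$ we have
\begin{equation}\label{eq:rare}
\E\,\omega\{C\in\mathcal C(Y):\ c\in C,\ \nu(C)\le\eta\}=o(T).
\end{equation}
Put $u_v(p)=\log\|z_p\|_v-\log\|w_p\|_v$ and $U_v=g^z_v(b,c)+g^w_v(b,c)+|u_v(b)|+|u_v(c)|$. Note that $\big|\log|\lambda_{bc}|_v\big|\le U_v$.

\begin{lemma}\label{lem:UI}
If $L\to\infty$, then $\E\int U_v\,\1[U_v>L\sigma_v]\,dv=o(T)$.
\end{lemma}
\begin{proof}
It suffices to treat each term of $U_v$ separately. Suppose that $g=g_v^z(b,c)>L\sigma_v$. By Lemma \ref{lem:cells}$(c)$, the $z$-cells at $v$ that contain $b,c$ and have depth more than $L\sigma_v/2$ have measure at least $g/3$. By Lemma \ref{lem:cells}$(a)$ and the definition of $\sigma_v$, each has $\nu(C)=O(L^{-1/2})$. Now apply Lemma \ref{lem:poles} and \eqref{eq:rare}.

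Next fix $X,v,c$ with $u=u_v(c)>L\sigma_v$. With conditional probability at least $1/2$, we have $a\ne b$ and $G_v(a,b)\le10\sigma_v$. In that case $|\lambda_{bc}|_v\ge e^{u-O(\sigma_v)}$, so $|F|_v\ge e^{u/2}$ by \eqref{eq:F}. The $z$-cells at $v$ that contain $c$ and $\infty$ and have depth in $(u/2,u]$ then belong to $\mathcal C(Y)$. They have measure at least $u/3$. Each has $\nu(C)=O(1/L)$, because its points satisfy $h_v\ge u/2-e_v$. So \eqref{eq:rare} applies again. The other cases are symmetric.
\end{proof}

\subsection{The configuration at a random place}

Choose the pair $(X,v)$ with probability proportional to $\Pr(X)\,\sigma_v\,dv$. The normalizing constant is $\Theta(T)$. We now pass to the ultraproduct of our sequence. Its finite probability spaces become Loeb spaces, for which Fubini's theorem holds in Keisler's form (see \cite{Cut}). For $x$ in the ultraproduct $K^*$ of the fields $K$, put
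\[|x|=\lim|x|_v^{1/\sigma_v}\in[0,\infty].\]
If $e_v/\sigma_v\to0$, then $|\cdot|$ is \emph{ultrametric}. Otherwise $|x|$ is a fixed positive power of the modulus of the limit of $x$ in $\C\cup\{\infty\}$, and we call this case \emph{archimedean}.

Given $(X,v)$, the points $a,b,c$ are independent. The point $a$ has the uniform law $\mu$ on $P$, and $b,c$ have law $\nu$. By the definition of $\sigma_v$, their coordinates almost surely have finite absolute value. Moreover, $\log|z_{pq}|$ and $\log|w_{pq}|$ are integrable for independent $p,q$, each of law $\mu$ or $\nu$. A \emph{$z$-disc} of radius $R$ is a set $\{p:|z_p-z_0|<R\}$ with $|z_0|<\infty$, and $w$-discs are defined in the same way. The $\mu$-measure and $\nu$-measure of a disc tend to zero with its radius, uniformly in the center. Put
\[\rho_z(p)=\operatorname*{ess\,inf}_{q\sim\nu}|z_{pq}|,\qquad \rho_w(p)=\operatorname*{ess\,inf}_{q\sim\nu}|w_{pq}|.\]

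\begin{lemma}\label{lem:product}
For almost every $(X,v)$ the following hold.\\
$(a)$ Every $z$-disc $B$ and $w$-disc $B'$ satisfy $\nu(B\cap B')=\nu(B)\nu(B')$.\\
$(b)$ In the ultrametric case, for all $\alpha,\beta,\gamma\in K^*$ of finite absolute value, $\nu$-almost every $p$ satisfies
\[|\alpha z_p+\beta w_p+\gamma|\ge\max\big(|\alpha|\rho_z(p),\,|\beta|\rho_w(p)\big).\]
\end{lemma}
\begin{proof}
Fix $k$ and put $N=k^2$. Choose $N$ points $x$ and $k$ points $y_1,\dots,y_k$ independently from $X$. Consider the $N\times N$ matrix
\[A_{x,(i,j)}=\frac1{z_{xy_i}\,w_{xy_j}}.\]
After clearing denominators in each row, its columns evaluate a basis of the polynomials of degree less than $k$ in each of $z,w$. By Lemma \ref{lem:generic}, $\det A\ne0$ almost surely, and we restrict to this event.

The entries of row $x$ satisfy $\log|A_{x,(i,j)}|_v\le M_v(x)$, where $M_v(x)=\max_ig_v^z(x,y_i)+\max_jg_v^w(x,y_j)$. Hence
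\[\Gamma_v=\sum_xM_v(x)+e_v\log N!-\log|\det A|_v\ge0 .\]
Lemma \ref{lem:UI} with $L=\sqrt k$ gives $\E\int M_v(x)\,dv=O\big(\sqrt k+k\,\delta(\sqrt k)\big)T$. By the product formula, the determinant contributes nothing to $\int\Gamma_v\,dv$. So the expectation of $Z_k=\lim\Gamma_v/(k^3\sigma_v)$ tends to zero as $k\to\infty$. By Fatou's lemma, almost every $(X,v)$ satisfies $\liminf_k\E[Z_k\mid X,v]=0$. Fix such a pair.

The following situation then cannot occur with probability tending to $1$ as $k\to\infty$, for any fixed $\eta>0$ and $0<q<1$:
\begin{itemize}
\item[$(*)$] the entries in some set of $J$ rows, or of $J$ columns, can be changed with relative errors of absolute value at most $q^{\eta k}$, so that these rows or columns have rank at most $J-\eta N$.
\end{itemize}
Indeed, write each of these rows or columns as its approximation plus an error, and expand $\det A$ by multilinearity. Each nonzero term uses at least $\eta N$ error vectors. Therefore $Z_k\ge\eta^2\log(1/q)-O(1/k)$.

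$(a)$ Let $t$ be $z-z_0$ or its reciprocal, and let $t'$ be $w-w_0$ or its reciprocal. We claim that
\begin{equation}\label{eq:corr}
\nu(|t|<R,\ |t'|<R')\ge\nu(|t|<R)\,\nu(|t'|<R').
\end{equation}
Otherwise, for some $q<1$ and $\eta>0$, the product $\nu(|t|<qR)\,\nu(|t'|<qR')$ exceeds the left side by $4\eta$. Consider the columns with $|t(y_i)|<qR$ and $|t'(y_j)|<qR'$.

Up to a factor depending only on $x$ or only on $i$, the number $1/z_{xy_i}$ equals $1/(1-t(y_i)/t(x))$. In each row with $|t(x)|\ge R$, truncate this geometric series after $\lceil\eta k\rceil$ terms. The relative error is at most $q^{\eta k}$, and the truncated rows span a space of dimension at most $k\lceil\eta k\rceil$. Treat the remaining rows with $|t'(x)|\ge R'$ in the same way. The chosen columns now have rank at most $2k\lceil\eta k\rceil$ plus the number of rows with $|t(x)|<R$ and $|t'(x)|<R'$. By the law of large numbers, $(*)$ holds with probability tending to $1$. This proves \eqref{eq:corr}.

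If the boundaries of $B$ and $B'$ are null, apply \eqref{eq:corr} to the four choices of $(t,t')$. Both sides add up to $1$, so equality holds in each. Any other disc is an increasing union of discs with null boundaries.

$(b)$ Suppose that the bound $|\beta|\rho_w(p)$ fails; the other case is symmetric. Then there are an affine function $f$ and numbers $R,\eta>0$ and $q<1$ such that the points $x$ with
\[|w_x-f(z_x)|<qR\quad\text{and}\quad\rho_w(x)\ge R\]
have measure more than $4\eta$. For such an $x$ put $t=w_x-f(z_x)$. Up to a factor depending only on $x$, the entry $A_{x,(i,j)}$ equals
\[\prod_{l\ne i}(z_x-z_{y_l})\prod_{l\ne j}\big(f(z_x)-w_{y_l}+t\big).\]
Almost surely $|f(z_x)-w_{y_l}|=|w_{xy_l}|\ge R$ for all $l$. So dropping the powers $t^e$ with $e\ge\eta k$ causes a relative error of at most $q^{\eta k}$. What remains is a polynomial of degree less than $2k$ in $z_x$ and less than $\eta k$ in $t$, whose coefficients do not depend on $x$. These rows therefore span a space of dimension at most $2k\lceil\eta k\rceil$. Again $(*)$ holds with probability tending to $1$, a contradiction.
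\end{proof}

\begin{lemma}\label{lem:indep}
For almost every $(X,v)$ and every $z$-disc or $w$-disc $B$, the variable $|F|$ and the event $c\in B$ are conditionally independent given $b$. The same holds with $b$ and $c$ exchanged.
\end{lemma}
\begin{proof}
For fixed $L$, the cells at $v$ of depth at most $L\sigma_v$ with $\nu(C)\ge1/L$ have measure at most $4L^2\sigma_v$. We apply Lemma \ref{lem:equi} to these cells, for every integer $L$. A cell with $\nu(C)<1/L$ trivially has $\E[\,|\nu_Y(C)-\nu(C)|\mid X]\le2/L$. So almost every $(X,v)$ has the following property. If $\mathcal A$ is any family of cells at $v$ whose depths and total measure are $O(\sigma_v)$, then the function $\phi(p)=\omega_v\{C\in\mathcal A:p\in C\}/\sigma_v$ satisfies $\nu_Y(\phi)=\nu(\phi)$ almost surely in the limit.

The indicator of any disc is an $L^1(\nu)$-limit of linear combinations of such functions and constants. In the archimedean case, average over caps whose boundary circles lie just inside the boundary of the disc. In the ultrametric case, put $\|z_0\|=\max(1,|z_0|)$. The disc $|z-z_0|<R$ is given by $\lim g_v(z,z_0)/\sigma_v>\log(\|z_0\|^2/R)$ if $R\le\|z_0\|$, and by $\lim g_v(z,\infty)/\sigma_v<\log R$ otherwise. So Lemma \ref{lem:cells}$(c)$, applied to a short interval of depths, gives the approximation.

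Hence $\nu_Y(B)=\nu(B)$ almost surely. This proves the first statement, because $Y$ determines $b$ and $|F|$. The second follows from the symmetry of $F$.
\end{proof}

\begin{lemma}\label{lem:nonarch}
For almost every $(X,v)$ we are in the ultrametric case, and $\rho_z,\rho_w$ are bounded away from zero. Moreover, $T\to\infty$.
\end{lemma}
\begin{proof}
Suppose that there are $z$-discs $B$ of arbitrarily small radius with $\nu(B)>0$. By the two parts of Lemma \ref{lem:indep}, conditioning on $b,c\in B$ does not change the law of $|F|$. By Lemma \ref{lem:product}$(a)$, it does not change the probability that $b$, or $c$, lies in a given $w$-disc. So as the radius tends to zero, $|w_{ab}|$, $1/|w_{bc}|$, and $1/|z_{ab}|$ stay bounded in probability, while $|z_{bc}|\to0$. By \eqref{eq:F}, $|F|\to\infty$ in probability. This is impossible, since $|F|$ is almost surely finite.

The same argument applies to $w$. Thus all discs of some positive radius are null, which bounds $\rho_z$ and $\rho_w$ from below. It also excludes the archimedean case, since countably many such discs cover $\C$. If $T=O(1)$, then $\int e_v\,dv=1$ and $\int\sigma_v\,dv=O(1)$ would give that case positive probability.
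\end{proof}

In the ultrametric case, two $z$-discs are nested or disjoint, and only countably many of them have rational radius and positive measure. Up to null sets, $|z_{bc}|$ and $\rho_z(c)$ are measurable functions of $c$ for the $\sigma$-algebra that these discs generate. So Lemmas \ref{lem:product}$(a)$ and \ref{lem:indep} have the following consequence for almost every $(X,v)$.
\begin{itemize}
\item[(I)] Given $b$, the three variables $|F|$, $(|z_{bc}|,\rho_z(c))$, and $(|w_{bc}|,\rho_w(c))$ are pairwise independent.
\end{itemize}

\begin{lemma}\label{lem:constant}
For almost every $(X,v)$ and $b$, the value $|\lambda_{bc}|$ is the same for almost all $c$.
\end{lemma}
\begin{proof}
We distinguish two cases.

\emph{Case 1: $\theta_v/\sigma_v\to0$.} For fixed $L$, spreadness and Markov's inequality give
\[\E\int h_v(b)\,\1[h_v(c)>L\theta_v]\,dv=O(T/L).\]
Since $b$ and $c$ are independent with the same law given $(X,v)$, it follows that $h_v(b)/\sigma_v\to0$ almost surely in this case. Likewise, Lemma \ref{lem:both} gives $s_v(b,c)/\sigma_v\to0$. Thus the coordinates of $b,c$ have absolute value at most $1$, and $\max(|z_{bc}|,|w_{bc}|)=1$. Almost all $a,a'\in P$ have coordinates of absolute value at most $1$ and satisfy $|z_{aa'}|=|w_{aa'}|=1$. Hence $|z_{ab}|=|w_{ab}|=1$ almost surely.

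Fix $b$. By (I), one of $|z_{bc}|,|w_{bc}|$ is almost surely $1$, say the second. Then \eqref{eq:F} gives $\max(|F|,1)=1/|z_{bc}|$. By (I), this variable is independent of itself, so it is constant.

\emph{Case 2: $\lim\theta_v/\sigma_v>0$.} We first show that, for almost every $b$ and every $\eta>0$,
\begin{equation}\label{eq:near}
\mu\{a:\ |z_{ab}|\le e^\eta\rho_z(b),\ |w_{ab}|\le e^\eta\rho_w(b)\}>0 .
\end{equation}
With $\nu$ in place of $\mu$, this follows from (I). To transfer it, consider the law in which $v$ is chosen proportionally to $\theta_v\,dv$, and $b,c$ are independent and uniform in $P$. Under this law, the limit of $(\log|z_{bc}|_v,\log|w_{bc}|_v)/\theta_v$ almost surely lies in the support of its conditional distribution given $(v,b)$. On the event $\sigma_v\le L\theta_v$, our law of $(v,b,c)$ is at most $O(L)$ times this one, by spreadness. So the same support contains that limit almost surely under our law, and \eqref{eq:near} follows.

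Define
\[\xi=\log\frac{|z_{bc}|}{\rho_z(b)},\qquad \zeta=\log\frac{|w_{bc}|}{\rho_w(b)},\qquad \Phi=\log\frac{|F|}{\rho_z(b)\rho_w(b)},\]
\[\Lambda(t)=\max\Big(2\log\frac{|z_{ab}|}{\rho_z(b)}-t,\ \ 2\log\frac{|w_{ab}|}{\rho_w(b)}+t\Big).\]
Almost surely $\xi,\zeta\ge0$, and by Lemma \ref{lem:product}$(b)$ also $\Lambda\ge0$. Given $b$, the random function $\Lambda$ and the variables $\xi,\zeta$ are mutually independent. The ultrametric inequality in \eqref{eq:F} gives
\begin{equation}\label{eq:upperPhi}
\Phi\le\Lambda(\xi-\zeta).
\end{equation}
We show in three steps that $\xi=\zeta=0$ almost surely.

\emph{Step 1: the law of $\Phi$.} For almost every $b$ and every $\eta>0$, the event that $\xi<\eta$ and $\rho_z(c)>e^{-\eta}\rho_z(b)$ has positive probability. To see this, intersect the countably many non-null $z$-discs of rational radius with the sets $\{\rho_z>q\}$ for rational $q$, and note that almost every $b$ avoids the null intersections. On this event, Lemma \ref{lem:product}$(b)$, applied to $\Delta=\Delta(a,b,c)$ as a function of $c$, gives
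\[|\Delta|\ge|w_{ab}|\rho_z(c)\ge e^{-2\eta}|w_{ab}z_{bc}|.\]
So \eqref{eq:upperPhi} is an equality up to $4\eta$. By (I), conditioning on this event changes neither the law of $\Phi$ nor that of $(\Lambda,\zeta)$. Let $\eta\to0$, and repeat the argument for $w$. We find that
\begin{equation}\label{eq:laws}
\text{given $b$, the variables $\Phi$, $\Lambda(-\zeta)$, and $\Lambda(\xi)$ have the same law.}
\end{equation}
By \eqref{eq:near}, this law has essential infimum $0$.

\emph{Step 2: the supports of $\xi$ and $\zeta$.} By Step 1 and symmetry, $|F|\ge\rho_z(c)\rho_w(c)$ almost surely. Given $b$, the variable $|F|$ is independent of $\rho_z(c)$ and has essential infimum $\rho_z(b)\rho_w(b)$. Hence
\[\rho_z(b)\rho_w(b)\ge\operatorname{ess\,sup}\rho_z\cdot\operatorname{ess\,inf}\rho_w .\]
The two factors on the left are independent and have positive infima. Taking both close to their infima shows that $\rho_z$ is almost surely constant. The same holds for $\rho_w$.

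Now apply Lemma \ref{lem:product}$(b)$ to $\Delta$, once as a function of $c$ and once as a function of $b$. We get $|\Delta|\ge\rho_z\max(|w_{ab}|,|w_{ac}|)\ge\rho_z|w_{bc}|$, that is, $\Phi\ge\zeta-\xi$. By symmetry, $\Phi\ge|\xi-\zeta|$. Given $b$, the variable $\Phi$ has essential infimum $0$ and is independent of each of $\xi,\zeta$. It follows that $\xi$ and $\zeta$ have the same support, for almost every $b$.

\emph{Step 3: convexity.} Suppose that $\xi$ and $\zeta$ are not both almost surely zero. By Step 2, neither is. For any $R>\rho_z$, countably many non-null $z$-discs of radius $R$ cover almost all of $X$. So for some $x>0$ there are two non-null $z$-discs of radius $e^x\rho_z$ at distance exactly $e^x\rho_z$. They are disjoint, so one of them, $B$, has measure at most $1/2$. In the same way we find $y>0$ and a $w$-disc $B'$ of radius $e^y\rho_w$ with $0<\nu(B')\le1/2$. By symmetry, assume $x\le y$. By Lemma \ref{lem:product}$(a)$, we can fix a typical $b\in B\cap B'$. For this $b$,
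\begin{equation}\label{eq:half}
\Pr(\xi=x)>0,\qquad\Pr(\xi\ge x)\ge\tfrac12,\qquad\Pr(\zeta\ge x)\ge\tfrac12,
\end{equation}
and $x$ lies in the support of $\zeta$.

Given $\xi=x$, inequality \eqref{eq:upperPhi} is strict with positive probability. Indeed, take $\eta=x/10$. With positive probability $|\zeta-x|<\eta$, and $a$ is close to $c$ in the sense of \eqref{eq:near}. Then $|z_{ab}|=|z_{bc}|$, so $\Lambda(\xi-\zeta)\ge2x-\eta$. On the other hand, \eqref{eq:F} with $b$ and $c$ exchanged gives $\Phi\le3\eta$.

Let $\psi(t)$ be the expectation of $\Lambda(t)$ over $a$. This is a finite, convex, Lipschitz function. Take expectations in \eqref{eq:upperPhi}, conditioned first on $\xi=x$, and then on $\zeta$ lying in a shrinking neighborhood of $x$. By (I) and \eqref{eq:laws},
\begin{equation}\label{eq:two}
\E\,\psi(-\zeta)=\E\,\Phi<\E\,\psi(x-\zeta),\qquad \E\,\psi(\xi)=\E\,\Phi\le\E\,\psi(\xi-x).
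\end{equation}
By convexity, $\psi(-t)-\psi(x-t)$ and $\psi(t)-\psi(t-x)$ are nondecreasing in $t$. Using \eqref{eq:half} and their values at $t=0$ and $t=x$, we get
\[\E[\psi(-\zeta)-\psi(x-\zeta)]\ge\frac{\psi(-x)-\psi(x)}2,\qquad \E[\psi(\xi)-\psi(\xi-x)]\ge\frac{\psi(x)-\psi(-x)}2 .\]
So the two left sides have a nonnegative sum, contradicting \eqref{eq:two}. Hence $\xi=\zeta=0$, and $|\lambda_{bc}|=\rho_z/\rho_w$ almost surely.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $b,c,p$ be random distinct points of $X$. Lemmas \ref{lem:constant} and \ref{lem:UI} give
\[\E\int\big|\log|\lambda_{bc}/\lambda_{bp}|_v\big|\,dv=o(T).\]
Since $T\to\infty$, w.h.p.\ all ratios among $\lambda_{bc},\lambda_{bp},\lambda_{cp}$ have height $o(T)$. By Lemma \ref{lem:generic}, w.h.p.\ the three points are not collinear. The identity $w_{cp}=w_{bp}-w_{bc}$ then gives
\[\frac{z_{bp}}{z_{bc}}=\frac{1-\lambda_{cp}/\lambda_{bc}}{1-\lambda_{cp}/\lambda_{bp}} .\]
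So there is $T_1=o(T)$ such that w.h.p.\ $h(z_{bp}/z_{bc})\le T_1$ for every ordering of the three points. Call such triples \emph{short}.

Give each short triple its probability as a weight. The total weight is at least $1/2$. The triples through a given pair have weight $O(m^{-2})$, and each triple has weight $O(m^{-2-\kappa})$. Repeatedly delete a point whose remaining triples have weight less than $1/(4m)$. This leaves a nonempty set $P_0$. Call two points of $P_0$ \emph{partners} if they lie in at least $\beta m^\kappa$ short triples within $P_0$. For a small enough constant $\beta>0$, every point of $P_0$ has at least $\beta m$ partners.

The elements of $K^*$ of height $o(T)$ form a subfield $K_0$. Identify each point with its $z$-coordinate, and view $K^*$ as an affine space over $K_0$. Short triples are collinear in this space. Call an internal subset of $P_0$, meaning an ultraproduct of subsets, \emph{flat} if it is nonempty and lies in a finite-dimensional affine subspace.

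Let $S$ be a flat set in a subspace $V$. Let $S'$ be the set of points with at least $\beta|S|/2$ partners in $S$. Double counting gives $|S'|\ge\beta m/2$. Suppose that some $c\in S'$ lies outside $V$. The lines from $c$ to distinct points of $V$ meet only at $c$. So the points of $P_0$ that form a short triple with $c$ and a point of $S$ make up a flat set of size $\Omega(m^\kappa|S|)$.

Choose $S$ so that $\lim\log|S|/\log m$ is within $\kappa/2$ of its supremum over all flat sets. Then $S'\subset V$. Since $|S'|=\Omega(m)$, the same argument gives $(S')'\subset V$. There are $\Omega(m^2)$ pairs of partners between $S'$ and $(S')'$. Let $W\subset V$ be the union of the short triples through these pairs.

Fix an affine basis of $V$, and let $d=\dim V$. For every fixed $\eta>0$, each point of $W$ has coordinates in this basis of height at most $\eta T$. By overspill, the same holds for some $\eta=o(1)$. Such coordinates lie in $K_0$, so they are unique. The coordinate map on $W$ is therefore internal. In other words, it comes from a sequence of injections of finite sets into $\C^d$, which send short triples to collinear triples.

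In the image, $\Omega(m^2)$ pairs lie on lines with at least $\beta m^\kappa$ points. By Theorem \ref{thm:ST}, some line contains $\Omega(m)$ image points. Let $p,q$ be two of the corresponding points of $W$. For any other such point $x$, the ratio $z_{xp}/z_{qp}$ is a ratio of coordinate differences, so it lies in $K_0$. Thus $\Omega(m)$ points have height $o(T)$ in the frame given by $p,q$. By Lemma \ref{lem:frame}, this contradicts the minimality of $T$, and Theorem \ref{thm:main} is proved.\qed

\section{A bound for all non-collinear sets}\label{sec:all}

We now treat points on a curve. Following Solymosi and Zahl \cite{SZ}, we count only coincidences between nearby pairs.

\begin{thmB}
We have $H(m)=\Omega(m^{3/2})$.
\end{thmB}
\begin{proof}
Let $P$ be a non-collinear set of $m$ points. By Theorem \ref{thm:main} with $\eps=1/2$ and $r=m/2$, we may assume that an irreducible curve $\gamma$ of bounded degree contains $\Omega(m)$ points of $P$. Choose $b\in P$ off $\gamma$ if $\gamma$ is a line, and on $\gamma$ otherwise. Take $b$ as the origin.

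Each line through $b$, and each circle centered at $b$, meets $\gamma$ in $O(1)$ points. So there is a set $A\subset P\cap\gamma$ of $k=\Omega(m)$ pairwise linearly independent vectors of distinct lengths. We may assume that $A$ lies on one semi-algebraic arc of bounded complexity, parametrized by a coordinate. Let $U$ consist of $k$ unit normals, one for each line $\ell_{ba}$ with $a\in A$, all on one semicircle. Let $t$ be the number of values $\langle a,u\rangle$ with $a\in A$ and $u\in U$. Then $k/2\le t\le2H(P)$.

Cut each of the two arcs into $s\le k$ intervals with $O(k/s)$ points each. A level set of $\langle a,u\rangle$ is a union of $O(1)$ points and monotone arcs in the parameter plane, so it meets $O(s)$ of the $s^2$ boxes. Classify the pairs $(a,u)$ by their value and their box. There are at most $Cts$ classes, for a constant $C\ge1$. Take $s=\lfloor k^2/(3Ct)\rfloor$; if this is zero, we are done. By Cauchy--Schwarz, at least $3k^2$ quadruples $(a,u,a',u')$ have both pairs in the same class. At most $2k^2$ of them have $a=a'$.

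Form a bipartite graph as follows. One side consists of the $O(k^2/s)$ pairs $(a,a')$ of distinct points in a common interval. The other consists of the $O(k^2/s)$ pairs $(u,u')$ in a common interval. Join them if $\langle a,u\rangle=\langle a',u'\rangle$. The graph has at least $k^2$ edges.

Two vertices $(a_1,a_1')$ and $(a_2,a_2')$ have at most four common neighbors. If $a_1=a_2$, then $u'$ is orthogonal to $a_1'-a_2'$, and each such $u'$ allows at most two $u$. The case $a_1'=a_2'$ is symmetric. Otherwise the two equations say that $u'=Mu$, where $M^{\mathsf T}a_i'=a_i$. The matrix $M$ is not orthogonal, since $a_1$ and $a_1'$ have different lengths. So $|u|=|Mu|=1$ has at most four solutions.

Theorem \ref{thm:fox} now gives $k^2=O((k^2/s)^{4/3})$. Hence $s=O(k^{1/2})$ and $t=\Omega(k^{3/2})$.
\end{proof}

\section{Distances between points and arbitrary lines}\label{sec:upper}

The construction uses many directions, in all of which the points project into one small additive set. In each direction we take a family of parallel lines whose offsets are nearly invariant under that set.

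\begin{thmC}
For every $\eps>0$ there is $c>0$ such that $D(m,n)=O(n^{1-c})$ whenever $m\le n^{2-\eps}$.
\end{thmC}
\begin{proof}
Assume $\eps<1$, and let $R_0$ be a large constant depending on $\eps$. For large $n$, choose a power of two $f$ such that $R=n^{(1-\eps/4)/f}$ lies in $[R_0,R_0^2]$. Then $2^f\ge n^c$ for some $c=c(\eps)>0$. Take the field $L\subset\R$ from Theorem \ref{thm:tower}. Let $U$ consist of $4^f$ of the elements of modulus $1$ given there, no two of them opposite.

Let $B(S)$ be the set of integers of $L$ all of whose conjugates lie in $[-S,S]$. The lattice $\mathcal O_L\subset\R^f$ has covolume at most $\Delta_0^{f/2}$, and it is $1$-separated in the maximum norm. Averaging and packing give
\[(S/\sqrt{\Delta_0})^f\le|B(S)|\le(2S+1)^f .\]
Identify $\R^2$ with $\C$ and put $P=B(R)+iB(R)$. If $R_0$ is large, then $|P|\ge R^{(2-\eps/2)f}\ge n^{2-\eps}$. Put $B_j=B(3qRj)$. For all $p\in P$ and $u\in U$,
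\[2q\operatorname{Re}(\bar up)=q\bar up+qu\bar p\in B_1 .\]

Choose an integer $J=O(\log R)$ with $7qRJ\le2^J$. Then $|B_0|=1$ and $|B_J|\le2^{Jf}$, so some $j<J$ satisfies $|B_{j+1}|\le2^f|B_j|$. Put $n_0=4^f|B_j|$. If $R_0$ is large, then $n_0\le(28qRJ)^f\le R^{(1+\eps/4)f}\le n$.

Let $\Theta$ be a set of $\lceil n/n_0\rceil$ real numbers that are distinct modulo $L$. Consider the lines
\[\{z\in\C:\ 2q\operatorname{Re}(\bar uz)=y+\vartheta\},\qquad u\in U,\quad y\in B_j,\quad\vartheta\in\Theta .\]
They are distinct, and there are at least $n$ of them. The distance from a point of $P$ to such a line has the form $|y'-\vartheta|/(2q)$ with $y'\in B_{j+1}$. So the number of distinct distances is at most
\[|\Theta|\,|B_{j+1}|\le\frac{2n}{n_0}\cdot2^f|B_j|=\frac{2n}{2^f}\le2n^{1-c}.\]
Keeping $m$ of the points and $n$ of the lines completes the proof.
\end{proof}

\end{document}
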